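\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imaginary}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Stability of geodesics of positive Lagrangians]{Stability and regularity of geodesics of positive Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

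\begin{abstract}
We determine which geodesics of closed positive Lagrangians are stable under perturbation of their endpoints, with no assumption on topology or transversality. A sufficiently differentiable geodesic is stable if and only if its tangent planes at stationary points have no conjugate points. The differentiability of the perturbed geodesic is governed by a sharp exponent, given at a saddle by the first Dirichlet eigenvalue of the link of a special Lagrangian cone.

It follows that any two nearby Lagrangians in a Hamiltonian isotopy class of positive Lagrangians are joined by a geodesic of any prescribed finite differentiability. The $C^{1,1}$ geodesics of spheres constructed by Solomon and Yuval are shown to be smooth. On the other hand, in every dimension at least two there are Hamiltonian isotopic positive Lagrangians joined by no smooth or cone-smooth geodesic.
\end{abstract}

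\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Throughout, $(X,\omega,J,\Omega)$ is a Calabi-Yau manifold of complex dimension $n\geq 2$, by which we mean a K\"ahler manifold with a nowhere zero holomorphic $n$-form. An oriented immersed Lagrangian is \emph{positive} if $\real\Omega$ restricts to a positive volume form on it. We write $\OO$ for a Hamiltonian isotopy class of closed connected embedded positive Lagrangians. Solomon~\cite{S1,S2} equipped $\OO$ with a Riemannian metric of non-positive curvature, and showed that geodesic connectedness of $\OO$ would imply uniqueness of special Lagrangians in it.

The geodesic equation is fully non-linear and degenerate elliptic. Weak solutions for graphs are studied in~\cite{Del,PR,RS,Xu}, and symmetric smooth solutions are found in~\cite{SY0}. Solomon and Yuval~\cite{SY1} observed that the level sets of the Hamiltonian of a geodesic sweep out special Lagrangian cylinders. They deduced that a geodesic between two \emph{spheres meeting transversally at two points} persists when an endpoint is perturbed~\cite[Theorem~1.6]{SY1}. Their geodesics are \emph{cone-smooth}, that is, smooth after the oriented blowup of finitely many stationary points. In~\cite[Theorem~1.3]{SY2} they proved that the perturbations of such a geodesic are $C^{1,1}$ if it is $C^1$. In both theorems the Hamiltonian has one non-degenerate maximum, one non-degenerate minimum, and no other critical point. The extension to other topologies and more critical points is proposed in~\cite[Section~1.2]{SY1}.

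Here we treat arbitrary closed Lagrangians and arbitrary critical sets. Saddles bring two new phenomena. They can destroy stability, and even when they do not, they limit the differentiability of the perturbed geodesic. Both effects are measured by a single number, computed from the tangent planes at the critical points.

There are parallels in the space of K\"ahler potentials. Chen, Feldman and Hu~\cite{CFH} joined nearby potentials by $C^4$ geodesics, Hu~\cite{Hu} found an obstacle to higher regularity, and Lempert--Vivas~\cite{LV} and Darvas~\cite{Dar} obstructed smooth geodesics by examining Hessians at special points. For linear degenerate elliptic equations, finite thresholds of regularity are classical~\cite{KN}. Our estimates combine Bernstein's method with the device of lifting the operator to the tangent bundle, for which see Krylov~\cite{Kr}.

\subsection{Statement of results}
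Let $L$ be a closed connected oriented $n$-manifold and let $M=[0,1]\times L$. In a time dependent Weinstein chart, a path of Lagrangians $(\Lambda_t)_t$ of type $L$ is the family of graphs of $d_xu(t,\cdot)$ for a \emph{potential} $u:M\to\R$. See Definition~\ref{dfn:potential}. The path has one derivative fewer than its potential, so $C^{1,1}$ potentials give Lipschitz geodesics. Endpoints are always smooth. Perturbing them amounts to adding a function $\phi\in C^\infty(\partial M)$ to the boundary values of $u$. We write $\|\cdot\|_k$ and $\|\cdot\|_{k,1}$ for the $C^k$ and $C^{k,1}$ norms.

A geodesic has a time independent Hamiltonian $h:L\to\R$. A critical point $p$ of $h$ does not move, and the tangent planes $(T_p\Lambda_t)_t$ form a geodesic of positive Lagrangian linear subspaces. We say that $(\Lambda_t)_t$ has \emph{no conjugate points} if, for every such $p$, no time in $(0,1]$ is conjugate to $0$ along this linear geodesic. This is a condition on a linear ordinary differential equation; see Definition~\ref{dfn:gamma}.

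\begin{thm}\label{thm:stable}
Let $u_0\in C^5(M)$ be the potential of a geodesic. The following are equivalent.
\begin{enumerate}[(a)]
\item The geodesic has no conjugate points.
\item There are $\delta,C>0$ such that for every $\phi\in C^\infty(\partial M)$ with $\|\phi\|_3<\delta$ there is a geodesic with potential $u\in C^{1,1}(M)$ satisfying
\[
u|_{\partial M}=u_0|_{\partial M}+\phi,\qquad \|u-u_0\|_{1,1}\leq C\|\phi\|_3.
\]
\end{enumerate}
In a given chart, the potential of a geodesic is determined by its boundary values.
\end{thm}

Definition~\ref{dfn:gamma} attaches an exponent $\gamma(p)\in(0,\infty]$ to each critical point. The \emph{critical exponent} $\gamma$ of the geodesic is the minimum of these. Absence of conjugate points is equivalent to $\gamma>2$. If the Hessian of $h$ at $p$ is semi-definite, then $\gamma(p)=\infty$. If $p$ is a \emph{saddle}, meaning that the Hessian is non-degenerate and indefinite, then
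\[
\gamma(p)\,(\gamma(p)+n-2)=\lambda_1,
\]
where $\lambda_1$ is the first Dirichlet eigenvalue of the link of the special Lagrangian cone tangent to the singular cylinder through $p$.

\begin{thm}\label{thm:regular}
Let $u_0$ be the potential of a geodesic with critical exponent $\gamma$, let $k$ be an integer with $2\leq k<\gamma$, and let $\phi,u$ be as in Theorem~\ref{thm:stable}.
\begin{enumerate}[(a)]
\item If $u_0\in C^{k+3}$ and $\|\phi\|_{k+1}$ is small enough, then $u\in C^{k-1,1}$ and
$\|u-u_0\|_{k-1,1}\leq C\|\phi\|_{k+1}$.
\item If $u_0\in C^7$ and $\|\phi\|_5$ is small enough, then $u\in C^{k-1,1}$. In particular, $u_0\in C^{k-1,1}$.
\end{enumerate}
\end{thm}

We give $\OO$ the $C^l$ topology in which the basic neighborhoods of $\Lambda$ consist of graphs of $d\phi$ over $\Lambda$ with $\|\phi\|_{l+1}$ small.

\begin{cor}\label{cor:open}
For every $\OO$ and every integer $k\geq 8$, the pairs joined by a geodesic with $C^{k-1,1}$ potential and critical exponent greater than $k$ form a $C^4$-open subset of $\OO\times\OO$ that contains the diagonal. Moreover, every $\Lambda\in\OO$ has a $C^2$ neighborhood any two points of which are joined by a Lipschitz geodesic.
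\end{cor}

In the setting of~\cite[Theorem~1.3]{SY2}, regularity $C^{1,1}$ improves to $C^\infty$.

\begin{thm}\label{thm:spheres}
Suppose $\Lambda_0,\Lambda_1\in\OO$ are spheres meeting transversally at two points. A cone-smooth geodesic of class $C^1$ joining them is smooth, and all pairs near $(\Lambda_0,\Lambda_1)$ are then joined by smooth geodesics.
\end{thm}

The next theorem shows that the threshold in Theorem~\ref{thm:regular} is sharp, and that~\cite[Theorem~1.6]{SY1} does not extend to saddles within the cone-smooth class. Example~\ref{ex:K3} gives smooth geodesics of tori in a K3 surface with any prescribed $\gamma\in(0,\infty)$. In particular, conjugate points do occur.

\begin{thm}\label{thm:sharp}
Let $(\Lambda_t)_t$ be a smooth geodesic with no conjugate points, and let $p$ be a saddle with $\gamma(p)\notin\Z$. There are arbitrarily $C^\infty$-small perturbations of $\Lambda_1$ for which the geodesic of Theorem~\ref{thm:stable} is not cone-smooth, and its potential is not of class $C^r$ for any real $r>\gamma(p)$.
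\end{thm}

Finally, geodesic connectedness fails.

\begin{thm}\label{thm:disconnected}
Let $n=2$ and let $\OO$ consist of surfaces of positive genus. For every $\Lambda_0\in\OO$ there is a non-empty $C^1$-open set of $\Lambda_1\in\OO$ that are joined to $\Lambda_0$ neither by a cone-smooth geodesic nor by a geodesic with $C^3$ potential. For every $n\geq2$, some class $\OO$ in a flat complex $n$-torus contains a pair joined by no cone-smooth geodesic.
\end{thm}

We do not decide whether all pairs in $\OO$ are joined by Lipschitz geodesics. Also, \cite[Theorem~1.6]{SY1} allows the given geodesic to have non-linear tangent cones, which our theorems do not. Whether such cones occur is asked in~\cite[Question~1.9]{SY2}.

\subsection{Outline}
Section~\ref{sec:background} writes the geodesic equation in terms of potentials and derives the structural facts used later. Section~\ref{sec:exponent} studies the critical exponent and converts the inequality $k<\gamma$ into a weight on $TM$. In Section~\ref{sec:estimates} this weight is used to bound $k$-th derivatives for an elliptic regularization of the equation. Derivatives along the cylinders are controlled by ellipticity, and the weight controls the rest. Section~\ref{sec:perturbation} proves Theorems~\ref{thm:stable}, \ref{thm:regular} and~\ref{thm:spheres}. Section~\ref{sec:obstructions} proves Theorems~\ref{thm:sharp} and~\ref{thm:disconnected}.

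\section{Background}\label{sec:background}
Section~\ref{ssec:potentials} fixes the definition of a geodesic of finite regularity. Section~\ref{ssec:linear} computes the linearization of the equation and estimates its second derivative. Section~\ref{ssec:comparison} gives a comparison principle and a scaling property.

\subsection{Geodesics and potentials}\label{ssec:potentials}
Points of $M$ are denoted by $z=(t,x)$, and the submanifolds $\{t\}\times L$ are called slices. An \emph{exact path} is a map $\Psi:M\to X$ that restricts to positive Lagrangian immersions $\Psi_t$ of the slices and satisfies $\Psi^*\omega=dt\wedge dh$ for a function $h$. Let $g$ be the induced metric on the slices and let $\nabla$ be its gradient. Then $\Psi_t^*\Omega=\rho e^{\ii\theta}\vol_g$, where $\rho$ is a positive function on $X$ and $|\theta|<\pi/2$. Put $\Theta=\Psi^*\real\Omega$. The \emph{horizontal vector field} $T$ is defined by $i_T\Theta=0$ and $dt(T)=1$. By~\cite[Remark~5.6]{S1},
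\begin{equation}\label{eq:horizontal}
d\Psi(T)=-(J+\tan\theta)\,d\Psi(\nabla h).
\end{equation}
The path is a \emph{geodesic} if $h$, which is determined up to a function of $t$, can be chosen with $Th=0$. The flow of $T$ provides \emph{horizontal coordinates}, in which $T=\partial_t$. In these coordinates the Hamiltonian $h$ of a geodesic is a function on $L$.

A \emph{chart} is a smooth map $\varphi:[0,1]\times N\to X$, where $N\subset T^*L$ is a fiberwise convex open neighborhood of the zero section, such that $\varphi|_M$ is an exact path and
\[
\varphi^*\omega=\textstyle\sum_i d\zeta_i\wedge dx^i+dt\wedge dH
\]
for a function $H$. Here $\zeta$ is the fiber coordinate. By Weinstein's theorem with a parameter, every smooth exact path extends to a chart.

A function $u$ on $M$ with $d_xu\in N$ defines the map $\Psi(t,x)=\varphi(t,x,d_xu)$. The phase of $\Psi_t$ is a function of the $2$-jet of $u$. It has a unique continuous real lift $\theta$ to the space of such jets with $|\theta|<\pi/2$ on the zero jets. A jet is \emph{admissible} if $|\theta|<\pi/2$. A $C^{1,1}$ function is admissible if almost all its $2$-jets lie in a compact set of admissible jets. For such a function,
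\begin{equation}\label{eq:hT}
h=u_t+H(t,x,d_xu),\qquad T=\partial_t+H_\zeta+B\,d_xh,
\end{equation}
where $B:T^*L\to TL$ depends smoothly on $(t,x,d_xu,D_x^2u)$. The second formula follows from~\eqref{eq:horizontal}, because $\partial_t+H_\zeta\partial_x-H_x\partial_\zeta$ spans $\ker d\varphi$. Define $G(u)=Th$. This is a smooth function of $(z,Du,D^2u)$, and
\begin{equation}\label{eq:G}
G(u)\,dt\wedge\Theta=dh\wedge\Theta,\qquad G(u+f(t))=G(u)+f_{tt}.
\end{equation}

\begin{dfn}\label{dfn:potential}
A \emph{potential of a geodesic} is an admissible $u\in C^{1,1}(M)$ with smooth boundary values such that $G(u)=0$ almost everywhere.
\end{dfn}

\subsection{The linearized equation}\label{ssec:linear}
Define a non-negative tensor tangent to the slices by
\[
A=\sec^2\theta\,\left(|\nabla h|^2g^{-1}-\nabla h\otimes\nabla h\right).
\]
Divergences on $M$ are taken with respect to $dt\wedge\Theta$. Since $\Theta$ is closed, $\dv T=0$.

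\begin{lemma}\label{lm:linear}
The linearization of $G$ at an admissible $u\in C^3$ is
\[
dG_u(v)=T^2v+\dv(A\,dv)+R_v(G(u)),
\]
where the vector field $R_v$ depends pointwise linearly on $d_xv$. If $G(u)=0$, the operator $P=dG_u$ is tangent to the regular part $Z$ of each level set of $h$. There it is a positive multiple of $\dv_Z(\rho\nabla^Z\,\cdot\,)$, taken in the metric induced from $X$.
\end{lemma}

\begin{proof}
The variation $Y$ of $\Psi$ satisfies
\begin{equation}\label{eq:variation}
\omega(Y,d\Psi\,\cdot\,)=d_xv-d_xv(H_\zeta)\,dt.
\end{equation}
Hence $Y=Y^\circ+d\Psi(R_v)$, where $Y^\circ=-(J+\tan\theta)d\Psi(\nabla v)$ and $R_v$ is tangent to the slices. Reparameterize the variation by the flow of $-R_v$, and denote the resulting derivatives by dots. Thus $\dot\Psi=Y^\circ$ and $\dot G=dG_u(v)-R_v(G(u))$.

By~\eqref{eq:horizontal}, $\omega(Y^\circ,d\Psi(T))=0$. So, evaluating~\eqref{eq:variation} on $T$ gives $-R_vh=d_xv(T-H_\zeta)$, and
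\[
\dot h=v_t+d_xv(H_\zeta)-R_vh=Tv.
\]
Next, $\dot\Theta=d\beta$ with $\beta=\Psi^*i_{Y^\circ}\real\Omega$. The form $\beta$ vanishes on slices, so $\beta=dt\wedge i_T\beta$. As $(\ii+\tan\theta)^2=-e^{-2\ii\theta}\sec^2\theta$, on slices we have $i_T\beta=-\sec^2\theta\,i_{\nabla h}i_{\nabla v}\Theta$. Therefore $dh\wedge\beta=-i_{A\,dv}(dt\wedge\Theta)$. Since $dt\wedge d\beta=0$, differentiating~\eqref{eq:G} yields
\[
\dot G\,dt\wedge\Theta=d(Tv)\wedge\Theta-d(dh\wedge\beta)=\left(T^2v+\dv(A\,dv)\right)dt\wedge\Theta.
\]

If $G(u)=0$, then $Pv=\dv(a\,dv)$ with $a=T\otimes T+A$, and $a\,dh=0$. By~\eqref{eq:horizontal}, in the metric of $Z$ the field $T$ is orthogonal to the slices and has length $\ell=\sec\theta\,|\nabla h|$. So the inverse metric of $Z$ is $\ell^{-2}a$, and $dt\wedge\Theta=\pm dh\wedge\ell^{-2}\rho\vol_Z$. The last assertion follows.
\end{proof}

Fix a metric $g_L$ on $L$, with Laplacian $\Delta$, and finitely many vector fields $E_i$ with $g_L^{-1}=\sum E_i\otimes E_i$. The fields $e_i=(g^{-1}g_L)^{1/2}E_i$ satisfy $g^{-1}=\sum e_i\otimes e_i$. Let $V_0=T$, and let $V_\alpha$, $\alpha\geq1$, enumerate the fields $\sec\theta\,(dh(e_i)e_l-dh(e_l)e_i)$ for $i<l$. The $V_\alpha$ are smooth functions of the $2$-jet of $u$. By Lemma~\ref{lm:linear}, the derivative of $G$ with respect to the Hessian is, at every admissible jet,
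\begin{equation}\label{eq:symbol}
a=T\otimes T+A=\textstyle\sum_{\alpha\geq0}V_\alpha\otimes V_\alpha.
\end{equation}
Let $G''$ denote the second derivative of $G$ with respect to the Hessian. The next lemma is what allows us to treat $k=2$.

\begin{lemma}\label{lm:null}
On a compact set of admissible jets, every symmetric $2$-tensor $\eta$ satisfies
\[
|G''(\eta,\eta)|\leq C|\eta|_*^2,\qquad\text{where}\quad |\eta|_*^2=\textstyle\sum_\alpha|\eta(V_\alpha,\cdot)|^2.
\]
\end{lemma}

\begin{proof}
Let $\partial_\eta$ denote differentiation with respect to the Hessian in the direction $\eta$. By~\eqref{eq:symbol},
\begin{equation}\label{eq:G2}
G''(\eta,\eta')=2\textstyle\sum_\alpha\eta'(\partial_\eta V_\alpha,V_\alpha),\qquad\text{so}\qquad|G''(\eta,\eta')|\leq C|\eta|\,|\eta'|_*.
\end{equation}
Put $\xi=d_xh$. Using $TM=\R T\oplus TL$, write $\eta=\eta_0+\eta_1+\eta_2$, where $\eta_0$ consists of the entries involving $T$, the tensor $\eta_2$ is the $(\nabla h,\nabla h)$ entry of the $TL$ block, and $\eta_1$ is the rest of that block. If $\xi=0$, let $\eta_2$ be the whole block. Then
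\[
|\eta_2|_*=0,\qquad |\eta_1|_*\leq C|\xi||\eta_1|,\qquad|\eta_0|+|\xi||\eta_1|\leq C|\eta|_*.
\]
By~\eqref{eq:G2} and the symmetry of $G''$, only $G''(\eta_1,\eta_1)$ remains to be estimated. In its expression~\eqref{eq:G2} the term $\alpha=0$ vanishes, as $\eta_1(T,\cdot)=0$. By~\eqref{eq:hT},
\[
\partial_{\eta_1}\xi=\eta_1(\partial_t+H_\zeta,\cdot)|_{TL}=-\eta_1(B\xi,\cdot)|_{TL}.
\]
For $\alpha\geq1$ the field $V_\alpha$ is linear in $\xi$ with smooth coefficients. So $|V_\alpha|\leq C|\xi|$ and $|\partial_{\eta_1}V_\alpha|\leq C|\xi||\eta_1|$, whence $|G''(\eta_1,\eta_1)|\leq C|\xi|^2|\eta_1|^2$.
\end{proof}

\subsection{Comparison and scaling}\label{ssec:comparison}
\begin{lemma}\label{lm:comparison}
Let $\epsilon\geq0$, let $D$ be open in the interior of $M$, and let $u_1,u_2\in C^0(\overline D)$ be admissible $C^{1,1}$ functions on $D$. If $G(u_1)+\epsilon\Delta u_1\geq G(u_2)+\epsilon\Delta u_2$ almost everywhere, then $\max_{\overline D}(u_1-u_2)=\max_{\partial D}(u_1-u_2)$. The same holds with the linear operator $P$ in place of $G$, without admissibility.
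\end{lemma}

\begin{proof}
Otherwise $w=u_1+st^2-u_2$ has an interior maximum for some $s>0$. By Jensen's lemma~\cite[Lemma~A.3]{CIL}, this point is a limit of points, outside any given null set, at which $D^2w\leq o(1)$. Along a subsequence, the jets of $u_1+st^2$ and $u_2$ converge to admissible jets with equal first derivatives and with Hessians $S_1\leq S_2$. The phase is monotone in the Hessian, its derivative being $-g^{-1}$. So the segment between the two jets is admissible, and $G+\epsilon\Delta$ is non-decreasing along it by~\eqref{eq:symbol}. But by~\eqref{eq:G} its value at $S_1$ exceeds its value at $S_2$ by at least $2s$. The proof for $P$ is the same.
\end{proof}

\begin{lemma}\label{lm:scaling}
Take coordinates $x$ centered at $p\in L$. Suppose that $\varphi(t,0,0)=q$ and $H(t,0,0)$ are independent of $t$. For $\lambda>0$ define $u_\lambda$ and $G_\lambda$ by
\[
u_\lambda(t,x)=\lambda^{-2}u(t,\lambda x),\qquad G_\lambda(u_\lambda)=(G(u))_\lambda.
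\]
As a function of $\lambda$ and the $2$-jet, $G_\lambda$ extends smoothly to $\lambda=0$. The limit $G_0$ is the geodesic operator of the flat space $T_qX$ in the linearized chart.
\end{lemma}

\begin{proof}
Since $\varphi(t,0,0)$ is constant, $H_x$ and $H_\zeta$ vanish at $(t,0,0)$. So the function $\lambda^{-2}(H(t,\lambda x,\lambda\zeta)-H(t,0,0))$ is smooth up to $\lambda=0$. The operator $G_\lambda$ is given by~\eqref{eq:hT} with this function in place of $H$ and with $B(t,\lambda x,\lambda d_xu,D_x^2u)$ in place of $B$.
\end{proof}

\section{The critical exponent}\label{sec:exponent}
In this section we define and compute the critical exponent, and construct the weight needed in Section~\ref{sec:estimates}. We fix a geodesic with potential $u_0\in C^5$ and work in its horizontal coordinates, which are of class $C^3$. By Lemma~\ref{lm:linear},
\[
P=\partial_t^2+\textstyle\sum_{\alpha\geq1}V_\alpha^2+V_*,\qquad V_*=\sum_{\alpha\geq1}(\dv V_\alpha)V_\alpha.
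\]
The fields $V_*$ and $V_\alpha$, $\alpha\geq 1$, are $C^2$ and annihilate both $t$ and $h$.

Let $p$ be a critical point of $h$, and let $h_p$ be the quadratic term of $h$ on $T_pL$. By~\eqref{eq:horizontal}, the point $q=\Psi_t(p)$ does not move. Differentiating~\eqref{eq:horizontal} at $p$ shows that $(t,y)\mapsto d(\Psi_t)_p(y)$ is a horizontally parameterized geodesic of linear subspaces of $T_qX$ with Hamiltonian $h_p$. It solves an ordinary differential equation whose data are determined by the $3$-jet of $u_0$ at $(0,p)$. Let $P_p$ be its linearized operator, acting on functions on $[0,1]\times T_pL$.

For $\alpha\geq1$, the field $V_\alpha$ is the contraction of a bivector with $dh$. So it vanishes at $p$, and its linearization $V_{\alpha,p}$ is trace free. Consequently $V_*$ vanishes to second order at $p$, and
\[
P_p=\partial_t^2+\textstyle\sum_{\alpha\geq1}V_{\alpha,p}^2.
\]
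On functions that are homogeneous polynomials in $y$ of a given degree, $P_p$ acts as an ordinary differential operator. Homogeneity always refers to positive dilations of $y$.

\begin{dfn}\label{dfn:gamma}
A time $\tau\in(0,1]$ is \emph{conjugate at $p$} if there is a non-zero family $Q=(Q_t)_t$ of quadratic forms on $T_pL$ with $P_pQ=0$ and $Q_0=Q_\tau=0$.

A \emph{barrier of degree $r$} at $p$ is a positive $r$-homogeneous $C^2$ function $W$ on $[0,1]\times(T_pL\setminus0)$ with $P_pW<0$. The supremum of the degrees of barriers at $p$ is denoted by $\gamma(p)$. The \emph{critical exponent} is $\gamma=\inf_p\gamma(p)$.
\end{dfn}

\begin{rem}\label{rem:lsc}
For small $r>0$ the function $(2-t^2)|y|^r$ is a barrier. If $W$ is a barrier, so is $W^s$ for $0<s\leq1$ and for $s$ slightly larger than $1$. Thus the positive degrees of barriers form the interval $(0,\gamma(p))$. Being a barrier is an open condition on $P_p$. So the infimum defining $\gamma$ is attained, and $\gamma$ is lower semi-continuous under $C^3$ convergence of potentials.
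\end{rem}

\begin{lemma}\label{lm:conjugate}
There is no conjugate time at $p$ if and only if $\gamma(p)>2$. If $h_p$ is semi-definite, then $\gamma(p)=\infty$.
\end{lemma}

\begin{proof}
Suppose $W$ is a barrier of degree $2$ and $Q,\tau$ are as in Definition~\ref{dfn:gamma}. After a change of sign, $Q/W$ has a positive maximum $c$ over $0\leq t\leq\tau$, attained with $0<t<\tau$. There $0\geq P_p(Q-cW)>0$, which is absurd.

Conversely, suppose no time is conjugate. For $\tau\in(0,1]$ there is then a unique family $W^\tau$ of quadratic forms on $[0,\tau]$ with $P_pW^\tau=-|y|^2$ that equals $|y|^2$ at both ends. It depends continuously on $\tau$ and is positive definite for small $\tau$. At a first $\tau$ where definiteness failed, $W^\tau\geq0$ would vanish at an interior point with $y\neq0$, and there $P_pW^\tau\geq0$. So $W^1$ is a barrier of degree $2$.

If $h_p$ is semi-definite, put $f=|h_p|+\epsilon|y|^2$. Since $V_{\alpha,p}h_p=0$ and $|dh_p|^2\leq C|h_p|$, both $V_{\alpha,p}f$ and $V_{\alpha,p}^2f$ are bounded by $C\epsilon|y||dh_p|\leq C\sqrt\epsilon f$. So for every $r>0$, the function $(2-t^2)f^{r/2}$ is a barrier when $\epsilon$ is small.
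\end{proof}

For a saddle $p$, put $Z_p=[0,1]\times\{y\neq0\,|\,h_p(y)=0\}$. The linear geodesic immerses $Z_p$ in $T_qX$ as a cone, which is imaginary special Lagrangian by~\cite[Theorem~1.1]{SY1}. Its link $S_p$ is a compact manifold with boundary. Let $\lambda_1>0$ be the lowest Dirichlet eigenvalue of $-\Delta_{S_p}$.

\begin{lemma}\label{lm:saddle}
At a saddle, $\gamma(p)(\gamma(p)+n-2)=\lambda_1$. For every $r>\gamma(p)$ there is a smooth $r$-homogeneous function $\psi$ on $[0,1]\times(T_pL\setminus0)$ that is positive somewhere, negative for $t=0,1$, and satisfies $P_p\psi>0$ on $\{\psi\geq0\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:linear}, along $Z_p$ the operator $P_p$ is a positive multiple of the Laplacian of the cone. On $r$-homogeneous functions it therefore acts as a positive multiple of $\mathcal L_r=\Delta_{S_p}+r(r+n-2)$. Let $f_1\geq0$ be an eigenfunction for $\lambda_1$ supported on one component of $S_p$. A barrier of degree $r$ restricts to $f>0$ with $\mathcal L_rf<0$. Integrating against $f_1$ gives $r(r+n-2)<\lambda_1$.

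To extend functions off the cone we use $N_\epsilon=(h_p^2+\epsilon|y|^4)^{r/4}$. On $|y|=1$ we have $N_\epsilon\to|h_p|^{r/2}$ uniformly as $\epsilon\to0$, and $P_pN_\epsilon=O(\epsilon^{\min(1,r/4)})$.

Suppose $r>0$ and $r(r+n-2)<\lambda_1$. The solution of $\mathcal L_rf=-1$ with boundary value $1$ is positive. Extend it to a smooth positive $r$-homogeneous function $W$. Then $P_pW<0$ on a conical neighborhood of $Z_p$. Choosing first $K$ large and then $\epsilon$ small, we obtain the barrier $W+K(2-t^2)N_\epsilon$. This proves the formula.

Suppose $r>\gamma(p)$. Choose a smooth $f_2$ such that $f_2<0$ and $\mathcal L_rf_2>0$ along $\partial S_p$. Put $f=f_1+sf_2$ on the component supporting $f_1$, and $f=-1$ elsewhere. For small $s>0$, the function $f$ is positive somewhere, negative on $\partial S_p$, and $\mathcal L_rf>0$ on $\{f\geq0\}$. Extend it to a smooth $r$-homogeneous function $\psi_0$, and put $\psi=\psi_0-KN_\epsilon$. For $K$ large, independently of $\epsilon$, the set $\{\psi\geq0\}$ lies in a conical neighborhood of $\{f\geq0\}$ on which $0<t<1$ and $P_p\psi_0\geq c|y|^r$ with $c>0$. Now take $\epsilon$ small.
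\end{proof}

A vector field $V$ on $M$ has a \emph{tangent lift} $\widehat V$ on $TM$, which generates the differential of its flow. It satisfies $\widehat V(df)=d(Vf)$, where $1$-forms are regarded as functions on $TM$. Put
\[
\widehat P=\textstyle\sum_{\alpha\geq0}\widehat V_\alpha^2+\widehat V_*.
\]

\begin{lemma}\label{lm:weight}
Let $2\leq k<\gamma$. There is a positive $k$-homogeneous $C^2$ function $W$ on $TM\setminus0$ such that $\widehat PW(z,y)<0$ whenever $dh_z=0$ or $y$ minimizes $W(z,\cdot)$ on $y+\ker dh_z$.
\end{lemma}

\begin{proof}
Fix $r\in(k,\gamma)$ and write $y=(y^0,y')\in\R\oplus TL$. Homogeneous functions are extended by zero to the zero section. Over $[0,1]\times\{p\}$, with $p$ critical, $\widehat P$ acts as $P_p$ in the variables $(t,y')$. Extend a barrier of degree $r$ at $p$ to a function $W_p$ by a local trivialization of $TL$. It remains a barrier at all nearby critical points. Cover the critical set by finitely many such neighborhoods, use $|y'|^r$ on its complement, and patch by a partition of unity on $L$. Adding $(2-t^2)|y^0|^r$ gives a positive $r$-homogeneous function $W_0$ on $TM\setminus 0$, which is $C^2$ because $r>2$. It satisfies $\widehat PW_0<0$ over the critical set, and hence over an open neighborhood $U\subset M$ of that set.

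Put $W_1=W_0+K(2-t^2)|dh(y)|^r$. All the lifted fields annihilate $dh$, so
\[
\widehat PW_1=\widehat PW_0-2K|dh(y)|^r.
\]
The functions $W_0$ and $W_1$ have the same minimizers on each translate of $\ker dh_z$. The unit vectors over $M\setminus U$ that are such minimizers form a compact set, on which $dh(y)\neq0$. So $\widehat PW_1<0$ there for $K$ large. By concavity of $s\mapsto s^{k/r}$, we may take $W=W_1^{k/r}$.
\end{proof}

\section{A priori estimates}\label{sec:estimates}
This section proves two estimates for the operator $G+\epsilon\Delta$, both uniform in $\epsilon$. Proposition~\ref{prop:small} controls the difference between a solution and $u_0$, and Proposition~\ref{prop:higher} gives higher derivatives. Both are deduced from Lemma~\ref{lm:key}.

We return to smooth product coordinates on $M$. The symbols $V_\alpha$ and $P=a^{il}\partial_{il}+b^i\partial_i$ refer to $u_0$. For $y\in\R^{n+1}$ write $f^{(m)}(z,y)=(y\cdot\partial_z)^mf(z)$. In this notation,
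\begin{equation}\label{eq:Phat}
\widehat Pf=\textstyle\sum_\alpha D^2_{z,y}f\left((V_\alpha,V_\alpha^{(1)}),(V_\alpha,V_\alpha^{(1)})\right)+b\cdot\partial_zf+b^{(1)}\cdot\partial_yf.
\end{equation}
We allow the list of fields $V_\alpha$ to be extended by finitely many zero fields. Limits and bounds in coordinates are locally uniform in $(z,y)$.

\begin{lemma}\label{lm:key}
Let $k$ be an integer with $2\leq k<\gamma$. There is no sequence $v_j\in C^{k+2}(M)$ with the following two properties.
\begin{enumerate}[(a)]
\item $\|v_j\|_k=1$, while $\|v_j\|_{k-1}\to0$ and $\|v_j|_{\partial M}\|_{k+1}\to0$.
\item In each coordinate system there are $V_{\alpha j}(z)\to V_\alpha$, $\dot V_{\alpha j}(z,y)\to V_\alpha^{(1)}$ and $b_j(z)\to b$ such that, writing
\begin{gather*}
a_j=\textstyle\sum_\alpha V_{\alpha j}\otimes V_{\alpha j},\qquad \dot a_j=\sum_\alpha(V_{\alpha j}\otimes\dot V_{\alpha j}+\dot V_{\alpha j}\otimes V_{\alpha j}),\\
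\Gamma_m=\textstyle\sum_\alpha|V_{\alpha j}D^mv_j|^2,
\end{gather*}
we have
\begin{equation}\label{eq:low}
a_j^{il}\partial_{il}D^{k-2}v_j=o(1),\qquad a_j^{il}\partial_{il}D^{k-1}v_j=O(1),
\end{equation}
and
\begin{multline}\label{eq:top}
a_j^{il}\partial_{il}v_j^{(k)}+k\,\dot a_j^{il}\partial_{il}v_j^{(k-1)}+b_j^i\partial_iv_j^{(k)}\\
+\tbinom k2(a^{il})^{(2)}\partial_{il}v_j^{(k-2)}+k\,(b^i)^{(1)}\partial_iv_j^{(k-1)}=o(1)(1+\Gamma_k).
\end{multline}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose there is one. Put $P_j=a_j^{il}\partial_{il}+b_j^i\partial_i$, and define $\widehat P_j$ by~\eqref{eq:Phat} with $V_{\alpha j},\dot V_{\alpha j},b_j$ in place of $V_\alpha,V_\alpha^{(1)},b$, keeping $b^{(1)}$. These operators are degenerate elliptic, and their coefficients converge to those of $P$ and $\widehat P$.

\textbf{Step 1:} \emph{$D^kv_j\to0$ uniformly on $\partial M$.} It suffices to treat $t=0$. Let $w$ be an $x$-derivative of $v_j$ of order $k-1$, and put $f(t,x)=w(t,x)-w(0,x)$. Then $f\to0$ uniformly and $|P_jf|\leq C_0$. On the box $0\leq t\leq s$, $|x-x_0|\leq s$, consider
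\[
\psi=|x-x_0|^2+C_1(2st-t^2).
\]
Since $a_j^{00}\to1$, we can fix $C_1\geq1$ so that $P_j\psi<-C_0$ for all small $s$ and large $j$. For fixed $s$ and large $j$ we have $|f|\leq\psi$ on the boundary of the box, and hence inside it. So $|\partial_tw(0,x_0)|\leq2C_1s$. Thus the derivatives of order $k$ with at most one $t$-derivative tend to zero on $\partial M$. The others do so by the first relation in~\eqref{eq:low} and induction on the number of $t$-derivatives.

\textbf{Step 2:} \emph{There are positive $\sigma_j\to0$ such that}
\begin{gather}
|\widehat P_jv_j^{(k)}|\leq C\Gamma_{k-1}^{1/2}+\sigma_j(1+\Gamma_k),\label{eq:lifted}\\
P_j|D^{k-1}v_j|^2\geq2\Gamma_{k-1}-C\|v_j\|_{k-1},\qquad P_j|D^kv_j|^2\geq\Gamma_k-C.\label{eq:bernstein}
\end{gather}
Indeed, $\partial_{y^i}v^{(k)}=k\,\partial_iv^{(k-1)}$. So $\widehat P_jv_j^{(k)}$ is the left side of~\eqref{eq:top} with $\binom k2a^{(2)}$ replaced by $k(k-1)\sum\dot V_{\alpha j}\otimes\dot V_{\alpha j}$. Expanding $a^{(2)}$ by~\eqref{eq:symbol}, we see that the two expressions differ by
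\[
k(k-1)\textstyle\sum_\alpha(V_\alpha^i)^{(2)}\,V_{\alpha j}\big(\partial_iv_j^{(k-2)}\big)+o(1).
\]
This gives~\eqref{eq:lifted}. The first inequality in~\eqref{eq:bernstein} follows from~\eqref{eq:low}. By~\eqref{eq:top} and polarization in $y$, we have $|P_jD^kv_j|\leq C+C\Gamma_k^{1/2}+o(1)\Gamma_k$, which gives the second.

\textbf{Step 3:} \emph{The maximum principle.} Let $W$ be the weight of Lemma~\ref{lm:weight} and fix a connection $\nabla^M$ on $M$. After passing to a subsequence and changing signs, the maximum of $(\nabla^M)^kv_j(y,\dots,y)/W$ over $TM\setminus0$ converges to some $c>0$, and it is attained over points converging to some $z_*$. Take coordinates on a compact neighborhood of $z_*$. There, the preceding quotient differs from $v_j^{(k)}/W$ by $o(1)$.

Choose $K_j\to\infty$ with $K_j\|v_j\|_{k-1}\to0$, and put
\[
\Phi_j=K_j|D^{k-1}v_j|^2+2\sigma_j|D^kv_j|^2-|z-z_*|^4.
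\]
Let $v_j^{(k)}/W+\Phi_j$ attain its maximum $c_j$ at $(z_j,y_j)$, normalized by $W(z_j,y_j)=1$. Then $c_j\to c$ and $z_j\to z_*$. By Step~1, $z_j\notin\partial M$ for large $j$. We may assume that $y_j\to y_*$ and that $D^kv_j(z_j)$ converges to a symmetric tensor $S$.

The function $v_j^{(k)}+(\Phi_j-c_j)W$ has a local maximum at $(z_j,y_j)$. Applying $\widehat P_j$ and using Step~2, we obtain at this point
\begin{align*}
0&\geq\widehat P_jv_j^{(k)}+(\Phi_j-c_j)\widehat P_jW+P_j\Phi_j-C\textstyle\sum_\alpha|V_{\alpha j}\Phi_j|\\
&\geq-c\,\widehat PW(z_*,y_*)+\big(2K_j\Gamma_{k-1}-C\Gamma_{k-1}^{1/2}\big)+\sigma_j\big(\Gamma_k-C\Gamma_k^{1/2}\big)-o(1).
\end{align*}
The second and third terms are bounded below by $-C/K_j$ and $-C\sigma_j$ respectively. Hence $\widehat PW(z_*,y_*)\geq0$, and $\Gamma_{k-1}(z_j)\to0$.

By Lemma~\ref{lm:weight}, the first conclusion gives $dh_{z_*}\neq0$, so the $V_\alpha$ span $\ker dh_{z_*}$. The second says that the contraction of $S$ with every $V_\alpha$ vanishes. So $S(y,\dots,y)$ is constant on $y_*+\ker dh_{z_*}$. Also $S(y,\dots,y)\leq cW(z_*,y)$ for all $y$, with equality at $y_*$. Thus $y_*$ minimizes $W(z_*,\cdot)$ on $y_*+\ker dh_{z_*}$, contrary to Lemma~\ref{lm:weight}.
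\end{proof}

Write $F_\epsilon(v)=G(u_0+v)+\epsilon\Delta v$.

\begin{prop}\label{prop:small}
Let $2\leq k<\gamma$ and $u_0\in C^{k+3}$. There are $\delta,C>0$ such that if $0\leq\epsilon\leq\delta$ and $v\in C^{k+2}(M)$ satisfies $\|v\|_k\leq\delta$, then
\[
\|v\|_k\leq C\left(\|F_\epsilon(v)\|_k+\|v|_{\partial M}\|_{k+1}\right).
\]
\end{prop}

\begin{proof}
Otherwise there are $\epsilon_j\to0$ and $w_j$ with $m_j=\|w_j\|_k\to0$ for which the norms on the right are $o(m_j)$. Using~\eqref{eq:G} and Lemma~\ref{lm:comparison} to compare $w_j$ with quadratic functions of $t$, we get $\|w_j\|_0=o(m_j)$. By interpolation, $v_j=w_j/m_j$ has property (a) of Lemma~\ref{lm:key}. We verify property (b).

Let the $V_{\alpha j}$ be the fields associated with $u_0+w_j$, together with the fields $\sqrt{\epsilon_j}E_i$. Then $a_j$ is the derivative of $F_{\epsilon_j}$ with respect to the Hessian at $w_j$. Let $b_j$ be the derivative with respect to the gradient. By a \emph{remainder} we mean an expression that vanishes when $w=0$ and depends smoothly on $\epsilon$ and the $k$-jet of $w$, uniformly in $(z,y)$. At $(\epsilon_j,w_j)$, a remainder differs from its linearization in $w$ at $\epsilon=0$, $w=0$ by $o(m_j)$.

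The expression $D^{k-2}F_\epsilon(w)$ is a remainder with linearization $D^{k-2}Pw$. The expression $D^{k-1}F_{\epsilon_j}(w_j)$ equals $a_j^{il}\partial_{il}D^{k-1}w_j$ plus a remainder. This proves~\eqref{eq:low}.

For $k\geq3$ take $\dot V_{\alpha j}=V_{\alpha j}^{(1)}$, which converges because $w_j\to0$ in $C^3$. The chain rule gives
\begin{equation}\label{eq:chain}
F_{\epsilon_j}(w_j)^{(k)}=a_j^{il}\partial_{il}w_j^{(k)}+k\,\dot a_j^{il}\partial_{il}w_j^{(k-1)}+b_j^i\partial_iw_j^{(k)}+\text{a remainder}.
\end{equation}
The linearization of the left side is $(Pw)^{(k)}$. So the linearization of the remainder consists of the last two terms on the left of~\eqref{eq:top} and terms of order at most $k-1$. Dividing by $m_j$ gives~\eqref{eq:top}.

For $k=2$ let $\dot V_{\alpha j}$ be $V_{\alpha j}^{(1)}$ with the term containing $D^3w_j$ omitted. It converges to $V_\alpha^{(1)}$ because $w_j\to0$ in $C^2$. Now~\eqref{eq:chain} holds with the additional term $G''(\eta,\eta)$, where $\eta=D^2w_j^{(1)}$. By Lemma~\ref{lm:null} this term is bounded by $Cm_j^2\Gamma_2$, so~\eqref{eq:top} holds again. In both cases Lemma~\ref{lm:key} is contradicted.
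\end{proof}

\begin{prop}\label{prop:higher}
Let $5\leq k<\gamma$ and $u_0\in C^5$. There is $\delta>0$ such that for every $K$, the smooth solutions of $G(u)+\epsilon\Delta u=0$ with
\[
0\leq\epsilon\leq\delta,\qquad\|u-u_0\|_4\leq\delta,\qquad\|u\|_{k-1}+\|u|_{\partial M}\|_{k+1}\leq K
\]
are bounded in $C^k$.
\end{prop}

\begin{proof}
Otherwise, for $\delta=1/j$ there is a bound $K(j)$ under which the $C^k$ norms are unbounded. Choose such a solution $(\epsilon_j,u_j)$ with $m_j=\|u_j\|_k$ so large that $K(j)$, and all terms below that depend only on the $(k-1)$-jet of $u_j$, are $o(m_j)$. Put $v_j=u_j/m_j$. Define $V_{\alpha j},a_j,b_j$ from $u_j$ as in the preceding proof, and take $\dot V_{\alpha j}=V_{\alpha j}^{(1)}$.

Differentiating the equation $k-2$ and $k-1$ times gives~\eqref{eq:low}. Differentiate it $k$ times. As $k\geq5$, no term contains two derivatives of $u_j$ of order at least $k$. The terms containing one such derivative are $m_j$ times the left side of~\eqref{eq:top}, with $a_j^{(2)},b_j^{(1)}$ in place of $a^{(2)},b^{(1)}$. Since $u_j\to u_0$ in $C^4$, this replacement causes an error $o(m_j)$. Again Lemma~\ref{lm:key} is contradicted.
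\end{proof}

\section{Proof of the perturbation theorems}\label{sec:perturbation}
Proposition~\ref{prop:exist} solves the regularized equation by the continuity method. The equation is not concave, so for $k=2$ a separate argument is needed to pass from second to third derivatives. This is Lemma~\ref{lm:third}, whose use of the weak Harnack inequality follows an idea of Caffarelli~\cite{Caf}. The theorems are then obtained by letting $\epsilon\to0$.

For $s\in[0,1]$ consider the problem
\begin{equation}\label{eq:continuity}
F_\epsilon(v)=-s\epsilon\Delta u_0,\qquad v|_{\partial M}=s\phi.
\end{equation}
For fixed $\epsilon>0$ and small $\|v\|_2$, it is uniformly elliptic.

\begin{lemma}\label{lm:third}
Let $u_0\in C^5$. There is $\delta>0$ such that for each fixed $\epsilon>0$ and $\phi$, the solutions $v\in C^4(M)$ of~\eqref{eq:continuity} with $\|v\|_2\leq\delta$ are bounded in $C^3$, uniformly in $s$.
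\end{lemma}

\begin{proof}
Suppose $\lambda_j=\max|D^3v_j|=|D^3v_j(z_j)|\to\infty$. Subtract affine functions from $\lambda_j^2v_j(z_j+z/\lambda_j)$ to make the $1$-jets at $0$ vanish. The Hessians of these functions are bounded and uniformly Lipschitz. By the Schauder estimates, a subsequence converges in $C^3_{loc}$ to a smooth function $v$, defined on $\R^{n+1}$ or on a half-space, with $D^3v(0)\neq0$ and $|D^2v|\leq C\delta$. It solves the uniformly elliptic equation for $D^2v$ obtained from~\eqref{eq:continuity} by freezing the point and the gradient. Let $\mathcal L=\bar a^{il}\partial_{il}$ be the linearization of that equation at $v$. We show that $D^2v$ is constant, which is a contradiction.

On a half-space, which we may take to be $\{t\geq0\}$, the boundary values of $v$ are quadratic. So $\partial_{x^i}v$ minus an affine function is a solution $f$ of $\mathcal Lf=0$ with bounded gradient that vanishes on the boundary. Krylov's boundary estimate~\cite[Theorem~9.31]{GT} bounds the oscillation of $f/t$ on the half-ball of radius $R$ by $C(R/R_0)^\kappa$ for all $R_0>R$, with $\kappa>0$. Hence $f$ is linear. So all second derivatives of $v$ other than $v_{tt}$ are constant, and the equation determines $v_{tt}$.

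On $\R^{n+1}$, differentiating the equation twice and using Lemma~\ref{lm:null} gives
\[
|\mathcal LD^2v|\leq C\,\bar a^{il}\,\partial_iD^2v\cdot\partial_lD^2v,
\]
with $C$ independent of $\epsilon$. Let $\mathcal K$ be the closure of the image of $D^2v$. If $\delta$ is small, then $f_S=|D^2v-S|^2$ is a bounded subsolution for each $S\in\mathcal K$. Apply the weak Harnack inequality~\cite[Theorem~9.22]{GT} to $\sup f_S-f_S$. It shows that for every $\sigma>0$, the proportion of the ball of radius $R$ on which $f_S<\sup f_S-\sigma$ tends to zero as $R\to\infty$. So any finitely many $f_S$ approach their suprema along a common sequence. By compactness there is $S_*\in\mathcal K$ with $|S_*-S|=\max_{S'\in\mathcal K}|S'-S|$ for all $S\in\mathcal K$. Taking $S=S_*$ shows that $\mathcal K$ is a point.
\end{proof}

\begin{prop}\label{prop:exist}
Let $2\leq k<\gamma$ and $u_0\in C^{k+3}$. If $\epsilon>0$ and $\|\phi\|_{k+1}$ are small enough, there is $u_\epsilon\in C^\infty(M)$ with boundary values $u_0+\phi$ such that
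\[
G(u_\epsilon)+\epsilon\Delta u_\epsilon=0,\qquad\|u_\epsilon-u_0\|_k\leq C(\epsilon+\|\phi\|_{k+1}).
\]
\end{prop}

\begin{proof}
Take $\delta$ as in Proposition~\ref{prop:small} and Lemma~\ref{lm:third}. Let $I$ be the set of $s\in[0,1]$ for which~\eqref{eq:continuity} has a solution $v\in C^{k+2,1/2}$ with $\|v\|_k<\delta$. Then $0\in I$. The linearization is uniformly elliptic with no term of order zero, so $I$ is open. By Proposition~\ref{prop:small}, each such solution satisfies $\|v\|_k\leq C(\epsilon+\|\phi\|_{k+1})\leq\delta/2$. In particular these solutions are bounded in $C^3$; for $k=2$ we use Lemma~\ref{lm:third}. The Schauder estimates then bound them in $C^{k+2,1/2}$, so $I$ is closed. At $s=1$ put $u_\epsilon=u_0+v$. Its equation and boundary values are smooth, so it is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
(a) As $\epsilon\to0$, a subsequence of $u_\epsilon$ converges in $C^{k-1}$ to an admissible $u\in C^{k-1,1}$ obeying the asserted estimate. The form $dh\wedge\Theta$ in~\eqref{eq:G} is the pull-back by $du:M\to T^*M$ of a fixed smooth form. Pull-backs of forms are weakly continuous under uniform convergence of uniformly Lipschitz maps, and $G(u_\epsilon)=-\epsilon\Delta u_\epsilon\to0$ uniformly. So $G(u)=0$ almost everywhere. By Lemma~\ref{lm:comparison}, $u$ is the only potential of a geodesic with its boundary values.

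(b) For $k\leq4$ this follows from (a). For $k\geq5$, apply Proposition~\ref{prop:exist} with $4$ in place of $k$, and then Proposition~\ref{prop:higher} successively with $5,\dots,k$. This bounds $u_\epsilon$ in $C^k$, so $u\in C^{k-1,1}$. For $\phi=0$, uniqueness gives $u=u_0$.
\end{proof}

We will twice use a logarithmic cutoff. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\epsilon>0$, the function $\chi_\epsilon(x)=\chi(\log|x|/\log\epsilon)$ equals $1$ near $0$, is supported in $|x|\leq\epsilon$, and satisfies
\begin{equation}\label{eq:cutoff}
|x||D\chi_\epsilon|+|x|^2|D^2\chi_\epsilon|\leq C/|\log\epsilon|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Uniqueness follows from Lemma~\ref{lm:comparison}. If there are no conjugate points, then $\gamma>2$ by Lemma~\ref{lm:conjugate} and Remark~\ref{rem:lsc}. The proof of Theorem~\ref{thm:regular}(a) with $k=2$ then gives (b).

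Conversely, assume (b) and let $p$ be a critical point. We use horizontal coordinates, with $x=0$ at $p$. Choose $\phi\geq0$ whose only zeros are non-degenerate minima at $(0,p)$ and $(1,p)$. Let $u_s$ be the solution given by (b) for $s\phi$. Then $|P(u_s-u_0)|\leq Cs^2$ almost everywhere. So along a sequence $s\to0$, the functions $(u_s-u_0)/s$ converge weakly-$*$ in $W^{2,\infty}$ to $v\in C^{1,1}$ with $Pv=0$ and $v|_{\partial M}=\phi$. The equation gives $v_{tt}=O(|x|)$, so $v$ vanishes on $[0,1]\times\{p\}$.

Let $\psi\geq0$ be a smooth function on $L$ whose only zero is a non-degenerate minimum at $p$, scaled so that $\psi\leq\phi$ on $\partial M$. Then $|P\psi|\leq C\psi$. So for $K$ large, $w=v-e^{-Kt}\psi$ satisfies $Pw\leq-c\psi$ with $c>0$. By Lemma~\ref{lm:comparison}, $w\geq0$. As $w$ is $C^{1,1}$ and vanishes over $p$, we get $w\leq C|x|^2$.

Let $Q$ be a family of quadratic forms with $P_pQ=0$ and $Q_0=Q_\tau=0$. Regarded as a function of $(t,x)$, it satisfies $PQ=O(|x|^3)$. By~\eqref{eq:cutoff}, $|P(\chi_\epsilon Q)|\leq o(1)\psi$ as $\epsilon\to0$. Comparison on $[0,\tau]\times L$ gives $|\chi_\epsilon Q|\leq o(1)w\leq o(1)|x|^2$. Since $\chi_\epsilon=1$ near $0$, it follows that $Q=0$.
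\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Openness follows from Theorem~\ref{thm:regular}(b), the estimate of Theorem~\ref{thm:regular}(a) with $k=4$, and Remark~\ref{rem:lsc}. The constant geodesic at $\Lambda$ has $h=0$, so $\gamma=\infty$ by Lemma~\ref{lm:conjugate}. Theorem~\ref{thm:stable}, applied to this geodesic, gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
The critical points of $h$, which include the cone points, lie in $\Lambda_0\cap\Lambda_1$. So they are the maximum and the minimum, and they are non-degenerate by~\cite[Lemma~5.11]{SY1}. Let $q$ be one of them. Choose a local chart as in Lemma~\ref{lm:scaling} whose zero section at time $t$ is tangent to $\Lambda_t$ at $q$. By cone-smoothness, the local potential $u$, normalized by $u(t,0)=0$, is a smooth function of $(t,|x|,x/|x|)$. Its expansion in $|x|$ has the form $\sum_{m\geq3}u_m$, with $u_m$ homogeneous of degree $m$. It suffices to show that each $u_m$ is a polynomial in $x$, because $u-\sum_{m\leq l}u_m$ is of class $C^l$ for every $l$.

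Letting $\lambda\to0$ in $G_\lambda(u_\lambda)=0$ gives $G_0(0)=0$. So the tangent planes form a linear geodesic, and its Hamiltonian is the definite quadratic term of $h$. Let $P_0$ be its linearized operator. By Lemma~\ref{lm:linear} and the maximum principle on a compact level set, a homogeneous function killed by $P_0$ and vanishing for $t=0,1$ is zero. On homogeneous polynomials of degree $m$, the Dirichlet problem for $P_0$ is a two-point boundary problem for an ordinary differential equation, so uniqueness implies solvability.

Suppose $U=\sum_{l<m}u_l$ is a polynomial in $x$. Since $u_\lambda=U_\lambda+\lambda^{m-2}u_m+O(\lambda^{m-1})$ away from $x=0$, Lemma~\ref{lm:scaling} gives
\[
G(U)(t,\lambda x)=-\lambda^mP_0u_m(t,x)+O(\lambda^{m+1}).
\]
As $G(U)$ is smooth, $P_0u_m$ is a polynomial in $x$. So are the boundary values of $u_m$, because $\Lambda_0$ and $\Lambda_1$ are smooth. By the preceding paragraph, $u_m$ is a polynomial. Thus the geodesic is smooth.

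By Lemma~\ref{lm:conjugate} it has $\gamma=\infty$. By Theorem~\ref{thm:regular}, nearby pairs are joined by geodesics with $C^7$ potentials that are $C^3$-close to the given one. Their Hamiltonians again have definite Hessians at all critical points. So they have $\gamma=\infty$, and they are smooth by Theorem~\ref{thm:regular}(b).
\end{proof}

\section{Obstructions}\label{sec:obstructions}
Section~\ref{ssec:loss} proves Theorem~\ref{thm:sharp} by producing a potential whose order of vanishing is not an integer, and shows that every critical exponent occurs. Section~\ref{ssec:none} proves Theorem~\ref{thm:disconnected}.

\subsection{Loss of regularity}\label{ssec:loss}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Use a chart extending the horizontal parameterization of the geodesic, so that $u_0=0$, and take coordinates $x$ centered at $p$. If $\psi$ is homogeneous of degree $r\geq2$ and $C^2$ away from $x=0$, then Lemma~\ref{lm:scaling} with $\lambda=|x|$ gives, for small $s$ and $x$,
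\begin{equation}\label{eq:homogeneous}
G(s\psi)=sP\psi+O(s^2|x|^r),\qquad P\psi=P_p\psi+O(|x|^{r+1}).
\end{equation}
Let $m>\gamma(p)$ be an even integer. Let $f\in C^\infty(L)$ equal $|x|^m$ near $p$ and be positive elsewhere. For small $s>0$, let $u$ be the potential of the geodesic with boundary values $0$ at $t=0$ and $sf$ at $t=1$. By Lemma~\ref{lm:comparison}, $0\leq u\leq s\max f$.

Since $|Pf|\leq Cf$, the function $f_1=(e^{Kt}-1)f$ satisfies $Pf_1\geq f$ for $K$ large. By~\eqref{eq:homogeneous} near $p$ and compactness elsewhere, $G(s_1f_1)\geq0$ for small $s_1>0$. Comparison with $s_1f_1$ shows that $u>0$ wherever $t>0$ and $x\neq p$.

Fix $r_0$ with $\lfloor\gamma(p)\rfloor<r_0<\gamma(p)$, and a barrier $W$ of degree $r_0$. Note that $r_0>2$. By~\eqref{eq:homogeneous} there are $s_0,R>0$ with $G(s_0W)\leq0$ for $|x|\leq R$. If $s$ is small, then $u\leq s_0W$ on the boundary of $[0,1]\times\{|x|\leq R\}$. Hence
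\begin{equation}\label{eq:upper}
0\leq u\leq C|x|^{r_0}.
\end{equation}

Given $r_1>\gamma(p)$, take $\psi$ of degree $r_1$ from Lemma~\ref{lm:saddle}. For small $R_1$ and $s_2$, we have $G(s_2\psi)\geq0$ on $D=\{\psi>0,\ |x|<R_1\}$. The part of $\partial D$ with $|x|=R_1$ is compact and $u>0$ there. On the rest of $\partial D$, the function $\psi$ vanishes. So $u\geq s_2\psi$ on $D$ for small $s_2$. Thus for some $t$, some $c>0$, and all small $x$ on some ray,
\begin{equation}\label{eq:lower}
u(t,x)\geq c|x|^{r_1}.
\end{equation}

Suppose $u\in C^r$, where without loss of generality $\gamma(p)<r<\lceil\gamma(p)\rceil$. By~\eqref{eq:upper}, its Taylor polynomial in $x$ of degree $\lfloor r\rfloor$ vanishes, so $u=O(|x|^r)$. If the geodesic is cone-smooth, then $u$ is smooth in the polar coordinates of a cone-smooth parameterization, whose radius is comparable with $|x|$. So~\eqref{eq:upper} improves to $u=O(|x|^{\lceil\gamma(p)\rceil})$. In either case~\eqref{eq:lower} is contradicted for $r_1$ close to $\gamma(p)$.
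\end{proof}

\begin{ex}\label{ex:K3}
Fix a small $\epsilon>0$. Let $f(a,c)$ be a real polynomial of bidegree $(4,4)$ that defines a smooth curve in $\mathbb P^1\times\mathbb P^1$ and is sufficiently close to
\[
(a^2+c^2-1)(4-a^2-c^2)-\epsilon(1+a^4)(1+c^4).
\]
The double cover $X=\{w^2=f(a,c)\}$ is a K3 surface with holomorphic symplectic form $\Sigma=da\wedge dc/w$. Its real locus $L$ is a torus, on which $\Sigma$ is a real area form and $c$ is a Morse function with two saddles. By Yau's theorem and hyperk\"ahler rotation, $X$ has a Calabi-Yau structure with $\real\Omega=\real\Sigma$ and $\omega=\imaginary\Sigma$.

The holomorphic vector field $Y$ on $\{c\neq\infty\}$ defined by $i_Y\Sigma=dc$ is tangent to the compact fibers of $c$, so its flow exists for all complex times. For $\tau>0$ put $\Psi_t=\exp(\ii\,t\tau Y)|_L$. Then $\Psi^*\Sigma=\Sigma|_L+\ii\,\tau\,dt\wedge dc$. Hence $\Psi$ is a horizontally parameterized smooth geodesic of embedded tori with Hamiltonian $\tau c$. At a saddle $p$, the linearization of $Y$ has real eigenvalues $\pm\lambda_p$, and its eigenlines are the null lines of $h_p$. So $S_p$ consists of four arcs of length $\tau\lambda_p$, and Lemma~\ref{lm:saddle} gives
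\[
\gamma(p)=\frac{\pi}{\tau\lambda_p}.
\]
As $\tau$ varies, $\gamma$ takes every positive value. The geodesic is stable exactly when $\tau\max_p\lambda_p<\pi/2$. Taking $\tau$ small shows that the loss of regularity in Theorem~\ref{thm:sharp} occurs arbitrarily close to the diagonal of $\OO\times\OO$.
\end{ex}

\subsection{Pairs joined by no geodesic}\label{ssec:none}
Let $n=2$ and $q\in\Lambda_0$. The form $\Sigma=\real\Omega+\ii\,\rho\,\omega$ on $T_qX$ satisfies $\Sigma\wedge\Sigma=0$ and $\Sigma\wedge\overline\Sigma\neq0$. So it is a complex symplectic form for another complex structure on $T_qX$, which we use from now on. Identify $(T_qX,\Sigma,T_q\Lambda_0)$ with $(\C^2,\det,\R^2)$. As in~\cite{Wei}, write the planes transverse to $\R^2$ as $\Pi_E=(E+\ii)\R^2$, with $E$ a real matrix. Since
\[
\det(E+\ii)=\det E-1+\ii\tr E,
\]
the plane $\Pi_E$ is Lagrangian when $\tr E=0$, and it is then positive for one orientation when $\det E\neq1$. Call a Lagrangian plane $\Pi_E$ \emph{separated} from $T_q\Lambda_0$ if $\det E>0$. In this case $E$ has no real eigenvector, so no complex line meets both planes non-trivially.

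\begin{lemma}\label{lm:separated}
Suppose $n=2$, and $T_q\Lambda_1$ is separated from $T_q\Lambda_0$ at each $q\in\Lambda_0\cap\Lambda_1$. If $\Lambda_0,\Lambda_1\in\OO$ are joined by a geodesic that is cone-smooth or has $C^3$ potential, then they are spheres.
\end{lemma}

\begin{proof}
Let $\Psi$ be a horizontal parameterization. A critical point $p$ of $h$ maps to an intersection point $q$, so there are finitely many. Take coordinates centered at $p$ and a unit vector $y$. As $s\to0^+$,
\[
\Psi_t(sy)=q+s\,c(t)+o(s),\qquad\partial_s\big(h(sy)\big)=s\,\kappa(y)+o(s),
\]
where $c$ is a $C^1$ curve in $T_qX\setminus0$, and the second expansion is uniform in $y$ with $\kappa$ continuous. Evaluate $\Psi^*\omega=dt\wedge dh$ and $\Psi^*\real\Omega$ on $(\partial_t,\partial_s)$, divide by $s$, and let $s\to0$. This gives $\Sigma(\dot c,c)=\ii\,\rho\,\kappa(y)$. If $\kappa(y)=0$, then $\dot c\in\C c$, so $c(0)\in T_q\Lambda_0$ and $c(1)\in T_q\Lambda_1$ lie on one complex line. This is excluded. Hence the radial derivative of $h$ has no zero on small circles about $p$, and the gradient of $h$ has index $1$ there. By the Poincar\'e--Hopf theorem, $L$ has positive Euler characteristic.
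\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disconnected}]
Let $n=2$ and choose $\Lambda\in\OO$ transverse to $\Lambda_0$. Suppose $T_q\Lambda=\Pi_E$ is not separated from $T_q\Lambda_0$ at an intersection point $q$, so $\det E\leq0$. Scale $E$ to $0$ and then move it to a small non-zero skew-symmetric matrix. This gives a smooth path of positive Lagrangian planes, all transverse to $T_q\Lambda_0$, that ends at a separated one.

Take Darboux coordinates $(x,\zeta)$ at $q$ with $\Lambda_0=\{x=0\}$ and $\Lambda=\{\zeta=0\}$. The planes of the path are graphs of $dQ_s$, $s\in[0,1]$, for quadratic forms $Q_s$ with $Q_0=0$. Deform $\Lambda$ through the graphs of the differentials of $x\mapsto Q_{s\chi_\epsilon(x)}(x)$. By~\eqref{eq:cutoff}, the new tangent planes are within $C/|\log\epsilon|$ of the path. So for small $\epsilon$ this is an exact isotopy through embedded positive Lagrangians. The graphs meet $\{x=0\}$ only at $q$, so no intersection is created. Doing this at each such $q$ yields $\Lambda_1\in\OO$ satisfying the hypothesis of Lemma~\ref{lm:separated}, which is a $C^1$-open condition. The first assertion follows.

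For $n>2$, take such a pair of tori $\Lambda_0',\Lambda_1'$ in $X'=(\C/\Z[\ii])^2$. Put
\[
X=X'\times(\C/\Z[\ii])^{n-2},\qquad\Lambda_i=\Lambda_i'\times(\R/\Z)^{n-2}.
\]
Suppose $\Psi$ is a horizontal parameterization of a cone-smooth geodesic joining $\Lambda_0$ and $\Lambda_1$. Let $x_l+\ii\,y_l$, $l\geq3$, be the additional coordinates. Lift $y_l\circ\Psi$ to a real function $f$ on $M$ vanishing at $t=0$. It vanishes over the critical points of $h$, which do not move. Being constant at $t=1$, it vanishes there too. Translation in $x_l$ preserves special Lagrangians and has Hamiltonian $y_l$. So by~\cite[Theorem~1.1 and Lemma~4.5]{SY1}, $f$ is harmonic on the compact cylinder over each regular value of $h$, and hence vanishes on it. By Sard's theorem and continuity, $f=0$.

Therefore each Lagrangian $\Lambda_t$ is tangent to $\partial_{x_l}$, and $dh(\partial_{x_l})=\omega(\partial_t\Psi,\partial_{x_l})=0$. By~\eqref{eq:horizontal}, $x_l\circ\Psi$ is independent of $t$. Restricting $\Psi$ to a fiber of $(x_3,\dots,x_n)\circ\Psi_0$ that avoids the cone points gives a smooth geodesic from $\Lambda_0'$ to $\Lambda_1'$, a contradiction.
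\end{proof}

\begin{rem}
Question~1.8 of~\cite{SY2} asks whether any two positive Lagrangian linear subspaces are joined by a linear geodesic. For $n=2$ the answer is negative. In the notation above, the linear geodesics issuing from $\R^2$ are $\exp(\ii\,tB)\R^2$ with $B\in\mathfrak{sl}_2(\R)$. If the endpoint is $\Pi_E$ with $\det E>0$, then $\det B=\lambda^2>0$ and $\det E=\coth^2\lambda>1$. So the positive planes with $0<\det E<1$ are not reached.
\end{rem}

\end{document}
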